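\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defin}[thm]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{section}

\begin{document}

\title[On the Balian-Low theorem for curvelets and shearlets]{On the Balian-Low theorem for curvelets, shearlets, and analytic wavelets}
\author{Claude}
\date{Autonomous unpublished manuscript}

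\begin{abstract}
We prove that $L^2(\R^2)$ has no orthonormal basis, and no Riesz basis, of well-localized curvelets or cone-adapted shearlets. Frames of this type are in fact uniformly redundant: a relatively dense set of their elements can be deleted. We also answer a question of Seip by showing that every Riesz wavelet for the Hardy space $H^2(\R)$ satisfies $\int|x||\psi(x)|^2\,dx=\infty$, where the power of $|x|$ is sharp. In each case, a well-localized basis would diagonalize, up to a compact error, a Calder\'on-Zygmund operator of nonzero index.
\end{abstract}

\maketitle

\section{Introduction}\label{introduction}

Let $\PP:=[1,\infty)\times[-\frac{\pi}{2},\frac{\pi}{2})\times\R^2$ be the set of scales, orientations, and positions. For $z=(s,\theta,b)\in\PP$, put
$$
U_zg(x):=s^{3/4}g\big(A_sO_{-\theta}(x-b)\big),
$$
where $A_s:=\operatorname{diag}(s,s^{1/2})$ and $O_\theta$ is the rotation by $\theta$. Consider functions $\psi_\lambda=U_{z_\lambda}g_\lambda$ with parameters $z_\lambda=(s_\lambda,\theta_\lambda,b_\lambda)$ whose profiles satisfy
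\begin{align}\label{molecule}
|\partial^\beta\widehat{g}_\lambda(\eta)|\leq C\,\frac{\min\{1,\,s_\lambda^{-1}+|\eta_1|+s_\lambda^{-1/2}|\eta_2|\}^M}{(1+|\eta|)^{2M}}
\end{align}
for $|\beta|\leq M$, with $C$ independent of $\lambda$. Following Grohs and Kutyniok \cite{GK2014}, we call such a family a system of \emph{parabolic molecules} of order $M$. As shown in \cite{GK2014}, the curvelets of Cand\`es and Donoho \cite{CD2004} and the usual band-limited and compactly supported cone-adapted shearlets \cite{KL2012} are examples.

The known well-localized curvelet and shearlet frames are redundant, and it is a long-standing question whether the redundancy can be removed; see, for example, \cite{MP2010}. For Gabor systems, the corresponding question is answered by the Balian-Low theorem, see \cite{BHW1995}.

\begin{thmA}
If $\{e^{2\pi imx}g(x-k)\}_{m,k\in\Z}$ is a Riesz basis for $L^2(\R)$, then
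$$\int_\R x^2|g(x)|^2\,dx+\int_\R\xi^2|\widehat g(\xi)|^2\,d\xi=\infty.$$
\end{thmA}

\noindent Versions of Theorem A for irregular systems and for homogeneous groups appear in \cite{GM2013,GOR2015,GRRV2020}. They do not cover systems that involve dilations, and Meyer's wavelet shows that such systems can be orthonormal bases of Schwartz functions. Orthonormal bases of shearlet type with discontinuous Fourier transforms were constructed in \cite{GLLWW2006}. The closest negative results that we know are those of Houska \cite{H2012}, which exclude well-behaved scaling functions for shearlet multiresolution analyses.

A related question concerns the Hardy space $H^2(\R):=\{h\in L^2(\R):\supp\widehat h\subseteq[0,\infty)\}$. Auscher proved the following in \cite{A1995}.

\begin{thmB}
If $\widehat\psi$ is continuous and $|\widehat\psi(\xi)|\leq C(1+|\xi|)^{-1/2-\varepsilon}$ for some $\varepsilon>0$, then $\{2^{j/2}\psi(2^jx-k)\}_{j,k\in\Z}$ is not an orthonormal basis for $H^2(\R)$.
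\end{thmB}

\noindent Whether a Schwartz function can generate a Riesz basis of wavelets for $H^2(\R)$ is a question that goes back to Seip \cite{S1992}; see the problem list \cite{BR2020}.

We answer both questions in the negative. Our main result is the following, in which relative separation and relative density refer to the usual parabolic geometry of $\PP$, recalled in Section \ref{preliminaries}.

\begin{thm}\label{Main}
Let $\{\psi_\lambda\}_{\lambda\in\Lambda}$ be a system of parabolic molecules of order $M$.
\begin{enumerate}
\item If $M\geq3$, then $\{\psi_\lambda\}_{\lambda\in\Lambda}$ is not a Riesz basis for $L^2(\R^2)$.
\item If $M\geq24$, the parameters are relatively separated, and $\{\psi_\lambda\}_{\lambda\in\Lambda}$ is a frame for $L^2(\R^2)$, then there is $\Lambda'\subseteq\Lambda$ such that $\{z_\lambda\}_{\lambda\in\Lambda'}$ is relatively dense in $\PP$ and $\{\psi_\lambda\}_{\lambda\in\Lambda\setminus\Lambda'}$ is still a frame.
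\end{enumerate}
\end{thm}

No lattice, group, or multiresolution structure is assumed, and the profile may change with $\lambda$. Part (1) does not even depend on parabolic scaling. It is a case of the next theorem, where $\angle(\xi,\ell)\in[0,\frac\pi2]$ is the angle between a vector $\xi$ and a line $\ell$ through the origin.

\begin{thm}\label{Moments}
Let $n$ be even, let $p,q>n$, and let $\{\psi_\lambda\}\subseteq L^2(\R^n)$. Suppose that there are $s_\lambda\geq1$, points $x_\lambda$, and lines $\ell_\lambda$ such that
$$
\lim_{R\to\infty}\sup_\lambda\int_{|\xi|>Rs_\lambda}|\widehat\psi_\lambda|^2\,d\xi=0
$$
and
$$
\int_{\R^n}|x-x_\lambda|^p|\psi_\lambda|^2\,dx+\int_{\R^n}\angle(\xi,\ell_\lambda)^p|\widehat\psi_\lambda|^2\,d\xi\leq Cs_\lambda^{-q}.
$$
Then $\{\psi_\lambda\}$ is not a Riesz basis for $L^2(\R^n)$.
\end{thm}

Both kinds of concentration matter. Wavelet bases concentrate only in position, the orthonormal ridgelets of \cite{D2000} concentrate only in direction, and the orthonormal wave atoms of \cite{DY2007} concentrate in position and near two lines.

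For shearlets we obtain a statement in the form of Theorem A. Put $B_{j,k}:=\left(\begin{smallmatrix}1&k\\0&1\end{smallmatrix}\right)A_{2^j}$. Given $\psi\in L^2(\R^2)$ and a lattice $\mathcal L$, consider the family
\begin{align}\label{shearlets}
\big\{2^{3j/4}\psi(B_{j,k}\,\cdot-m):j\geq0,\ |k|\leq\lceil2^{j/2}\rceil,\ m\in\mathcal L\big\}.
\end{align}
A \emph{cone-adapted shearlet system} is a finite union of families \eqref{shearlets}, of their images under the exchange of the two coordinates, and of families of lattice translates of $L^2$ functions.

\begin{thm}\label{Shearlet}
If some subfamily of a cone-adapted shearlet system is a Riesz basis for $L^2(\R^2)$, then one of the generators $\psi$ in \eqref{shearlets} satisfies
$$
\int_{\R^2}(x_1^2+x_2^4)|\psi(x)|^2\,dx+\int_{\R^2}\frac{\xi_2^4}{\xi_1^4}|\widehat\psi(\xi)|^2\,d\xi=\infty.
$$
\end{thm}

The same method settles Seip's question.

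\begin{thm}\label{Hardy}
Let $\Lambda\subseteq(0,\infty)\times\R$, and suppose that $\{a^{-1/2}\psi(\frac{\cdot-b}{a})\}_{(a,b)\in\Lambda}$ is a Riesz basis for $H^2(\R)$.
\begin{enumerate}
\item If $\Lambda=\{(\alpha^j,\alpha^j\beta k):j,k\in\Z\}$ with $\alpha>1$ and $\beta>0$, then $\int_\R|x||\psi|^2\,dx=\infty$.
\item If $\Lambda$ is arbitrary and $\psi\in L^p(\R)$ for some $p>2$, then $\int_\R|x|\log(2+|x|)|\psi|^2\,dx=\infty$.
\end{enumerate}
\end{thm}

Unlike Theorem B, part (1) needs neither orthogonality nor decay of $\widehat\psi$. The power of $|x|$ is sharp, since $\widehat\psi=\one_{[1,2]}$ gives an orthonormal basis with $\int|x|^t|\psi|^2\,dx<\infty$ for $0\leq t<1$. We have not optimized the orders in Theorem \ref{Main}.

Section \ref{preliminaries} explains the method and its sources and collects the tools. Section \ref{SectionLocalization} shows that bases localized in position and direction exist exactly in odd dimensions. Theorems \ref{Moments}--\ref{Hardy} are proved in Section \ref{SectionBL}, and Theorem \ref{Main} in Section \ref{SectionMain}.

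\section{Preliminaries}\label{preliminaries}

The notation $A\lesssim B$ stands for $A\leq CB$ with a constant independent of the running variables, and $A\approx B$ for the two-sided bound. We use $\widehat h(\xi)=\int h(x)e^{-2\pi ix\cdot\xi}\,dx$, denote Fourier multipliers by $m(D)$, and identify a function of $x$ with the operator of multiplication by it. The synthesis operator of a countable family $\{\psi_\lambda\}_{\lambda\in\Lambda}$ is
$$
Sc:=\sum_{\lambda\in\Lambda}c_\lambda\psi_\lambda,\qquad c\in\ell^2(\Lambda).
$$
The family is Bessel if $S$ is bounded, a frame if $S$ is also onto, and a Riesz basis if $S$ is invertible. On vector-valued sequences, $S$ acts componentwise.

Our starting point is the proof of the $T1$ theorem for compactness by Mitkovski and Stockdale \cite{MS2023}. They represent an operator in a continuous frame, discard the entries far from the diagonal by a Schur test, and show that the remaining entries vanish at infinity. This gives a tail estimate of Riesz-Kolmogorov type, and hence compactness. We apply this idea to
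$$
TS-S\Delta,
$$
where $T$ is a Calder\'on-Zygmund operator with unitary symbol and $\Delta$ is the diagonal operator obtained by sampling the symbol. If $S$ is invertible and this difference is compact, then $\ind T=0$. To prove uniform redundancy, we move $T$ around $\PP$ and use the tail estimate itself.

Several other ideas are borrowed. The approximate diagonalization of pseudodifferential operators by curvelets is studied in \cite{S1998,CD2005,HMS2008}. Index and $K$-theory obstructions to localized bases are known for Wannier functions \cite{LT2022,MMP2023}. The use of the projection onto $\ker S$ to find removable parts of a frame follows \cite{BCHL2006}.

Let $X:=\R^n\times S^{n-1}$, and let $X^+$ be its one-point compactification. Let $\cA$ be the $C^*$-algebra on $L^2(\R^n)$ generated by the identity, the compact operators, and the operators $f\,m(D)$, where $f\in C_0(\R^n)$ and $m\in C(S^{n-1})$ is extended homogeneously of degree zero. We use two classical facts. First, $f\,m(D)\mapsto f(x)m(\xi)$ extends to a unital $*$-homomorphism of $\cA$ onto $C(X^+)$, the symbol map, whose kernel consists of the compact operators; see \cite{C1979}. Second, if a square matrix $T$ over $\cA$ has a smooth invertible symbol $\sigma$ that equals $I$ for large $|x|$, then $T$ is Fredholm and
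\begin{align}\label{indexformula}
\ind T=c_n\int_X\tr\big((\sigma^{-1}d\sigma)^{2n-1}\big),\qquad c_n\neq0.
\end{align}
This is the Euclidean case of the Atiyah-Singer theorem, in the form given by Fedosov and H\"ormander; see \cite[Section 19.3]{H1985} and \cite{BS1978}.

A symbol is \emph{even} if $\sigma(x,-\xi)=\sigma(x,\xi)$. We view even symbols as functions on $\R^n\times\RP^{n-1}$. Fix a smooth map $\sigma^0:\R^{2n-1}\to U(n)$ that equals $I$ outside the unit ball and represents a generator of $\pi_{2n-1}(U(n))$. The integral over $\R^{2n-1}$ of the form in \eqref{indexformula} is nonzero for this map, see \cite{BS1978}. When $n=2$, one can take a map of degree one onto $SU(2)=S^3$.

\begin{lemma}\label{parity}
If $n$ is even, then an operator with the even symbol $\sigma^0(x,\xi_2/\xi_1,\dots,\xi_n/\xi_1)$ has nonzero index. If $n$ is odd, then every square matrix over $\cA$ with invertible even symbol has index zero.
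\end{lemma}

\begin{proof}
The map $(x,\xi)\mapsto(x,-\xi)$ preserves the orientation of $X$ for even $n$ and reverses it for odd $n$. In the first case, the halves $\xi_1>0$ and $\xi_1<0$ make the same nonzero contribution to \eqref{indexformula}. In the second case, deform the symbol through invertible even symbols to a smooth one that equals $I$ for large $|x|$. The integral in \eqref{indexformula} then equals its own negative.
\end{proof}

We now recall the geometry of $\PP$ from \cite{S1998,CD2005}. Let $e_\theta:=(\cos\theta,\sin\theta)$, and let $|\theta-\theta'|$ denote distance modulo $\pi$. For $z=(s,\theta,b)$ and $z'=(s',\theta',b')$, set
\begin{align*}
d(z,z')&:=|\theta-\theta'|^2+|b-b'|^2+|e_\theta\cdot(b-b')|+|e_{\theta'}\cdot(b-b')|,\\
\omega(z,z')&:=\max\{s/s',s'/s\}+\max\{s,s'\}\,d(z,z'),
\end{align*}
and $\NN(z,L):=\{z':\omega(z,z')\leq L\}$. Since
\begin{align}\label{tilt}
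|e_\theta\cdot y|\leq|e_{\theta'}\cdot y|+|\theta-\theta'||y|,
\end{align}
$d$ satisfies the triangle inequality up to a constant, and therefore
\begin{align}\label{submult}
\omega(z,z'')\lesssim\omega(z,z')\,\omega(z',z'').
\end{align}
A family $\{z_\lambda\}$ is \emph{relatively separated} if $\sup_z\#\{\lambda:z_\lambda\in\NN(z,3)\}<\infty$. It is \emph{relatively dense} if, for some $L$, it meets $\NN(z,L)$ for every $z\in\PP$.

Define a measure $\nu$ on $\PP$ by
$$
\int F\,d\nu:=\sum_{s\in\{1,2,4,\dots\}}s^2\iint F(s,\theta,b)\,d\theta\,db.
$$
The set of $(\theta',b')$ with $d(z,z')\leq r$ has measure $\lesssim r^2$, and $\approx r^2$ if $r\leq1$. Thus $\nu(\NN(z,3))\gtrsim1$ and $\nu(\NN(z,L))\lesssim L^2\log(2L)\lesssim L^3$ for $L\geq1$. If $\{z_\lambda\}$ is relatively separated, then the sets $\NN(z_\lambda,3)$ have bounded overlap, so \eqref{submult} gives
\begin{align}\label{counting}
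\#\{\lambda:z_\lambda\in\NN(z,L)\}\lesssim L^3.
\end{align}
Summing over dyadic values of $\omega$, we get, for all $z\in\PP$ and $R\geq0$,
\begin{align}\label{tails}
\int_{\NN(z,R)^c}\omega(z,z')^{-4}\,d\nu(z')+\sum_{z_\lambda\notin\NN(z,R)}\omega(z,z_\lambda)^{-4}\lesssim\frac1{1+R}.
\end{align}

We use a continuous curvelet frame as a reference. Choose smooth real functions $u_0$ and $u$ on $[0,\infty)$, supported in $[0,2]$ and $[\frac12,2]$, with $u_0(r)^2+\sum_{j\geq1}u(2^{-j}r)^2=1$. Choose a smooth real even function $v$ supported in $[-1,1]$ with $\int v^2=1$. Put
$$
\varphi_{1,\theta}(\xi):=\pi^{-1/2}u_0(|\xi|),\qquad
\varphi_{s,\theta}(\xi):=u(|\xi|/s)\,v\big(s^{1/2}\angle(\xi,\R e_\theta)\big)\quad(s=2,4,\dots).
$$
Then
\begin{align}\label{partition}
\sum_ss^{1/2}\int\varphi_{s,\theta}(\xi)^2\,d\theta=1.
\end{align}
Define $\phi_z$ by $\widehat\phi_z(\xi):=s^{-3/4}e^{-2\pi ib\cdot\xi}\varphi_{s,\theta}(\xi)$. By \eqref{partition} and Plancherel's theorem,
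$$
Wh(z):=\langle h,\phi_z\rangle=s^{-3/4}\big(\varphi_{s,\theta}(D)h\big)(b)
$$
is an isometry from $L^2(\R^2)$ into $L^2(\nu)$. For $s\geq2$, the functions $\varphi_{s,0}(A_s\eta)$ have uniformly bounded derivatives of each order and are supported where $|\eta_1|\approx1$ and $|\eta_2|\lesssim1$. Hence the $\phi_z$ are parabolic molecules of every order.

For $z=(s,\theta,b)$, write $\eta=A_s^{-1}O_{-\theta}\xi$ and $\rho:=s^{-1}+|\eta_1|+s^{-1/2}|\eta_2|$. Then $|\widehat{U_zg}(\xi)|=s^{-3/4}|\widehat g(\eta)|$. Since $\dist(\xi,\R e_\theta)=s^{1/2}|\eta_2|$, we have
\begin{align}\label{angle}
\rho\approx\frac{1+|\xi|}{s}\qquad\text{and}\qquad\rho\,\angle(\xi,\R e_\theta)\lesssim s^{-1/2}(1+|\eta|).
\end{align}
The next lemma is a form of the almost orthogonality estimates of \cite{CD2005,GK2014}. We include a short proof.

\begin{lemma}\label{orthogonality}
If $\psi$ and $\psi'$ are parabolic molecules of order $24$ with parameters $z$ and $z'$, then $|\langle\psi,\psi'\rangle|\lesssim\omega(z,z')^{-4}$, with a constant depending only on those in \eqref{molecule}.
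\end{lemma}

\begin{proof}
Let $t\geq1$. By \eqref{molecule} and Plancherel's theorem, the $L^2$ norm of $\psi$ outside $\{x:|A_sO_{-\theta}(x-b)|\leq t\}$ is $\lesssim t^{-24}$. So is the $L^2$ norm of $\widehat\psi$ outside $\{\xi:|\eta|\leq t,\ \rho\geq1/t\}$. Hence $|\langle\psi,\psi'\rangle|\lesssim t^{-24}$, unless both sets meet the corresponding sets for $\psi'$.

Suppose that they do, and that $s\leq s'$. A common frequency gives $s'\lesssim t^2s$ and $|\theta-\theta'|\lesssim t^2s^{-1/2}$ by \eqref{angle}. A common point gives $|b-b'|\leq2ts^{-1/2}$ and, by \eqref{tilt},
$$|e_\theta\cdot(b-b')|+|e_{\theta'}\cdot(b-b')|\lesssim t^3/s.$$
Thus $d(z,z')\lesssim t^4/s$, and $\omega(z,z')\leq C_0t^6$ for an absolute constant $C_0$. If $\omega(z,z')\geq2C_0$, the choice $t^6=\omega(z,z')/(2C_0)$ proves the lemma. Otherwise, the Cauchy-Schwarz inequality suffices.
\end{proof}

\section{Existence of bases among localized systems}\label{SectionLocalization}

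In this section we isolate the property shared by all directional systems, and we determine the dimensions in which a basis can have it. Let $P\{\cdots\}$ denote the coordinate projection in $\ell^2(\Lambda)$ onto the indices that satisfy the condition in braces. Subsets of $\RP^{n-1}$ are identified with double cones in $\R^n$.

\begin{defin}\label{localized}
A Bessel family $\{\psi_\lambda\}\subseteq L^2(\R^n)$ is localized, with positions $x_\lambda\in\R^n$ and directions $\ell_\lambda\in\RP^{n-1}$, if the operators
$$
\one_E\,S\,P\{x_\lambda\in F\}\qquad\text{and}\qquad\one_\Gamma(D)\,S\,P\{|x_\lambda|\leq R,\ \ell_\lambda\in\Gamma'\}
$$
are compact whenever $E,F\subseteq\R^n$ are disjoint closed sets, one of which is bounded, $\Gamma,\Gamma'\subseteq\RP^{n-1}$ are disjoint closed sets, and $R>0$.
\end{defin}

\noindent Computing Hilbert-Schmidt norms, we see that a Bessel family is localized if, for all such sets,
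\begin{align}\label{HS}
\sum_{x_\lambda\in F}\int_E|\psi_\lambda|^2\,dx<\infty\qquad\text{and}\qquad\sum_{|x_\lambda|\leq R,\ \ell_\lambda\in\Gamma'}\int_\Gamma|\widehat\psi_\lambda|^2\,d\xi<\infty.
\end{align}
For an even symbol $\sigma$, let $\Delta_\sigma$ be the diagonal operator with entries $\sigma(x_\lambda,\ell_\lambda)$. The splitting in the next proof is that of Kasparov's lemma, see \cite[Chapter 5]{HR2000}.

\begin{prop}\label{diagonalization}
A Bessel family is localized if and only if $TS-S\Delta_\sigma$ is compact for every $T\in\cA$ with even symbol $\sigma$.
\end{prop}

\begin{proof}
Assume that the family is localized. Let $f\in C_c(\R^n)$ be real, and let $\varepsilon>0$. Put
$$E_k:=f^{-1}\big([(k-\tfrac12)\varepsilon,(k+\tfrac12)\varepsilon)\big),\qquad P_k:=P\{x_\lambda\in E_k\},\qquad f_\varepsilon:=\sum_kk\varepsilon\one_{E_k}.$$
Only finitely many $E_k$ are nonempty, and
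$$
f_\varepsilon S-S\Delta_{f_\varepsilon}=\varepsilon\sum_{|k-l|=1}(k-l)\one_{E_k}SP_l+\varepsilon\sum_{|k-l|\geq2}(k-l)\one_{E_k}SP_l.
$$
By orthogonality, the first term has norm at most $2\varepsilon\|S\|$. The second is compact, because $E_k$ and $E_l$ have disjoint closures when $|k-l|\geq2$ and only $E_0$ is unbounded. Since $\|f-f_\varepsilon\|_\infty\leq\varepsilon/2$, the operator $fS-S\Delta_f$ lies within $3\varepsilon\|S\|$ of a compact operator. As $\varepsilon$ is arbitrary, it is compact.

The same argument with the level sets of a real $m\in C(\RP^{n-1})$ shows that the operator $(m(D)S-S\Delta_m)P\{|x_\lambda|\leq R\}$ is compact for every $R$. Hence
$$
m(D)fS-S\Delta_{fm}=m(D)(fS-S\Delta_f)+(m(D)S-S\Delta_m)\Delta_f
$$
is compact. The operators $m(D)f$, the identity, and the compact operators span a dense subspace of the operators with even symbol. This proves one implication.

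For the converse, choose a continuous $f$, constant near infinity, with $f=1$ on $E$ and $f=0$ on $F$. Then
$$\one_ESP\{x_\lambda\in F\}=\one_E(fS-S\Delta_f)P\{x_\lambda\in F\}$$
is compact. Next choose $f\in C_c(\R^n)$ with $f=1$ for $|x|\leq R$, and a continuous $m$ with $m=0$ on $\Gamma$ and $m=1$ on $\Gamma'$. With $P=P\{|x_\lambda|\leq R,\ \ell_\lambda\in\Gamma'\}$, the operator $\one_\Gamma(D)SP=\one_\Gamma(D)(S\Delta_{fm}-m(D)fS)P$ is compact.
\end{proof}

\begin{thm}\label{General}
The space $L^2(\R^n)$ has a localized Riesz basis if and only if $n$ is odd. In that case it has a localized orthonormal basis.
\end{thm}

\begin{proof}
Let $n$ be even, and suppose that a localized Riesz basis exists. Take $T$ with the unitary even symbol $\sigma$ of Lemma \ref{parity}. By Proposition \ref{diagonalization}, applied to each entry, $T-S\Delta_\sigma S^{-1}$ is compact. Since $\Delta_\sigma$ is unitary, $\ind T=0$. This contradicts Lemma \ref{parity}.

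For odd $n$, we use the following consequence of the Brown-Douglas-Fillmore theorem and its universal coefficient theorem; see \cite{BDF1977} and \cite[Chapter 7]{HR2000}. Let $Z$ be a finite complex with $K^0(Z)$ free, and let $\{y_k\}$ be a sequence with every tail dense in $Z$. Let $\tau$ be a unital injective $*$-homomorphism of $C(Z)$ into the Calkin algebra such that every invertible matrix over $C(Z)$ has an image of index zero. Then there is an orthonormal basis in which each $\tau(\sigma)$ is the class of $\operatorname{diag}(\sigma(y_k))$.

Take $Z=(\R^n\times\RP^{n-1})^+$, choose all $y_k\neq\infty$, and let $\tau$ invert the symbol map. By Bott periodicity, $\widetilde K^0(Z)=K^1(\RP^{n-1})$, and this group vanishes because $n-1$ is even; see \cite[Section 2.7]{At1967}. The indices vanish by Lemma \ref{parity}. The resulting basis is localized by Proposition \ref{diagonalization}.
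\end{proof}

\begin{rem}
The basis obtained for odd $n$ comes with no rate of concentration. We do not know whether it can be made of parabolic molecules when $n\geq3$.
\end{rem}

\section{Balian-Low theorems for directional and analytic systems}\label{SectionBL}

For Theorems \ref{Moments} and \ref{Shearlet}, it is enough by Theorem \ref{General} to check \eqref{HS}. Note that the pairs of sets in Definition \ref{localized} are at a positive distance from each other.

\begin{proof}[Proof of Theorem \ref{Moments}]
Suppose that $\{\psi_\lambda\}$ is a Riesz basis, so that $\|\psi_\lambda\|_2\geq c>0$. Choose $R$ so that, for all $\lambda$, the norms of $\psi_\lambda$ outside $B(x_\lambda,R)$ and of $\widehat\psi_\lambda$ outside $B(0,Rs_\lambda)$ are at most $c/4$. For $y\in\R^n$ and $t\geq1$, put $\Pi:=\one_{B(0,Rt)}(D)\one_{B(y,R+1)}$. If $|x_\lambda-y|\leq1$ and $s_\lambda\leq t$, then $\|\Pi\psi_\lambda\|_2\geq c/2$. On the other hand,
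$$
\sum_\lambda\|\Pi\psi_\lambda\|_2^2=\|\Pi S\|_{HS}^2\leq\|S\|^2\|\Pi\|_{HS}^2\lesssim t^n.
$$
So there are $\lesssim t^n$ such indices. Since $q>n$, it follows that
\begin{align}\label{localsum}
\sup_y\sum_{|x_\lambda-y|\leq1}s_\lambda^{-q}<\infty.
\end{align}
By Chebyshev's inequality, the two sums in \eqref{HS} are at most
$$
C\sum_{x_\lambda\in F}s_\lambda^{-q}\dist(x_\lambda,E)^{-p}\qquad\text{and}\qquad C\dist(\Gamma,\Gamma')^{-p}\sum_{|x_\lambda|\leq R}s_\lambda^{-q}.
$$
Both are finite by \eqref{localsum}, where we use $p>n$ if $F$ is unbounded. This contradicts Theorem \ref{General}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Shearlet}]
Assume that the integrals are finite for every generator. Condition \eqref{HS} passes to finite unions and to subfamilies, and it is unaffected by exchanging the coordinates. It holds for the lattice translates of an $L^2$ function, with the lattice points as positions and arbitrary directions. It remains to verify it for \eqref{shearlets}.

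For $\lambda=(j,k,m)$, let $x_\lambda:=B_{j,k}^{-1}m$, and let $\ell_\lambda$ be the line of slope $2^{-j/2}k$. We have
$$
|B_{j,k}^{-1}y|\lesssim2^{-j}|y_1|+2^{-j/2}|y_2|.
$$
In particular, the lattice $B_{j,k}^{-1}\mathcal L$ has a fundamental domain of bounded diameter and of area $\approx2^{-3j/2}$. So every unit ball contains $\lesssim2^{3j/2}$ of its points. The first sum in \eqref{HS} equals
$$
\int_{\R^2}|\psi(y)|^2\sum_{j,k}\#\{m:x_\lambda\in F,\ x_\lambda+B_{j,k}^{-1}y\in E\}\,dy.
$$
Each count is $\lesssim2^{3j/2}$, since $E$ or $F$ is bounded. It is zero unless $|B_{j,k}^{-1}y|\geq\dist(E,F)$, which forces $2^j\lesssim|y_1|+y_2^2$. There are $\lesssim2^{j/2}$ values of $k$, so the inner sum is $\lesssim y_1^2+y_2^4$.

In the second sum, substitute $\xi=B_{j,k}^T\eta$. The slope of $\xi$ is $2^{-j/2}(k+\eta_2/\eta_1)$, so $\angle(\xi,\ell_\lambda)\leq2^{-j/2}|\eta_2/\eta_1|$. Thus $\xi\in\Gamma$ and $\ell_\lambda\in\Gamma'$ force $2^{j/2}\lesssim|\eta_2/\eta_1|$. At scale $j$ there are $\lesssim2^{2j}$ indices with $|x_\lambda|\leq R$. The sum is therefore $\lesssim\int|\eta_2/\eta_1|^4|\widehat\psi(\eta)|^2\,d\eta$.
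\end{proof}

On $H^2(\R)$, a Toeplitz operator provides the nonzero index.

\begin{proof}[Proof of Theorem \ref{Hardy}]
Let $J:=[1,2]$. Put $f(x):=e^{2\pi ix}$ on $J$ and $f(x):=1$ elsewhere. Then $f$ is Lipschitz and unimodular with winding number one. If $P_+$ is the projection onto $H^2(\R)$, the Toeplitz operator $P_+f$ on $H^2(\R)$ therefore has index $-1$. Let $\Delta$ be the diagonal unitary whose entry at $(a,b)$ is $f(b)$ if $a<1$ and $1$ if $a\geq1$. If $fS-S\Delta$ were compact, then $P_+f-S\Delta S^{-1}=P_+(fS-S\Delta)S^{-1}$ would be compact, and the index would be zero. Hence
\begin{align}\label{infiniteHS}
\infty=\|fS-S\Delta\|_{HS}^2\leq\int_\R|\psi(y)|^2\big(F_1(y)+4F_2(y)\big)\,dy,
\end{align}
where
$$
F_1(y):=\sum_{(a,b)\in\Lambda,\ a<1}|f(b+ay)-f(b)|^2,\qquad F_2(y):=\#\{(a,b)\in\Lambda:a\geq1,\ b+ay\in J\}.
$$
Each term of $F_1$ is $\lesssim\min\{1,a|y|\}^2$, and it vanishes unless $b\in J$ or $b+ay\in J$.

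In case (1), it follows that
$$F_1(y)\lesssim\sum_{j<0}\alpha^{-j}\min\{1,\alpha^j|y|\}^2\lesssim|y|.$$
If $j\geq0$ and $\alpha^j(y+\beta k)\in J$, then $0<y+\beta k\leq2$. This leaves boundedly many $k$, and boundedly many $j$ for each $k$. So $F_2\lesssim1$, and \eqref{infiniteHS} proves (1).

In case (2), assume that the integral in the statement is finite. We may take $p<\infty$. By continuity of translations and dilations, two wavelets with parameters $(a,b)$ and $(a',b')$ have inner product at least $\|\psi\|_2^2/2$ in modulus when $|a'/a-1|+|b'-b|/a$ is small enough. The Bessel inequality then shows that $\Lambda$ has boundedly many points in each box $[2^j,2^{j+1})\times[t,t+2^j)$. Consequently,
$$
F_1(y)\lesssim\sum_{j<0}(2^{-j}+|y|)\min\{1,2^j|y|\}^2\lesssim|y|\log(2+|y|).
$$
Write $F_2=\sum_{j\geq0}n_j$, where $n_j$ counts the points with $2^j\leq a<2^{j+1}$. The same box estimate gives $n_j(y)\lesssim1+|y|$ and $\int_{-Y}^Yn_j\lesssim2^{-j}Y$ for $Y\geq1$. With $r:=p/(p-2)$, H\"older's inequality yields
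$$
\int_\R|\psi|^2n_j\,dy\lesssim\int_{|y|>Y}|y||\psi|^2\,dy+2^{-j/r}Y\|\psi\|_p^2.
$$
Taking $Y=2^{j/(2r)}$ and summing in $j$, we get $\int|\psi|^2F_2<\infty$. This contradicts \eqref{infiniteHS}.
\end{proof}

\section{Redundancy of curvelet and shearlet frames}\label{SectionMain}

We now take $n=2$ and prove a version of Proposition \ref{diagonalization} that is uniform over $\PP$. Identify $\sigma\in C(\R^3\cup\{\infty\})$ with the even symbol $\sigma(x,\xi_2/\xi_1)$. For $w=(s_0,\theta_0,b_0)\in\PP$ and $T\in\cA$ with symbol $\sigma$, put $T_w:=U_wTU_w^*$ and
$$
\sigma_w(s,\theta,b):=
\begin{cases}
\sigma\big(A_{s_0}O_{-\theta_0}(b-b_0),\,s_0^{1/2}\tan(\theta-\theta_0)\big),&s\geq s_0,\\
\sigma(\infty),&s<s_0.
\end{cases}
$$
Rigid motions permute the $\phi_z$ and preserve $\nu$ and $\omega$. In the estimates below we may therefore assume that $w=(s_0,0,0)$. We treat the reference frame first.

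\begin{lemma}\label{reference}
If $T\in\cA$ has symbol $\sigma\in C(\R^3\cup\{\infty\})$, then
$$
\lim_{L\to\infty}\sup_{w\in\PP}\big\|\one_{\NN(w,L)^c}(WT_w-\sigma_wW)\big\|=0.
$$
\end{lemma}

\begin{proof}
The operators with this property form a closed subspace that contains the identity. If $\widehat g\in C_c^\infty(\{\xi_1\neq0\})$, then the $U_wg$ are molecules of order $24$, uniformly in $w$. By Lemma \ref{orthogonality} and \eqref{tails}, the subspace contains every rank-one operator whose range is spanned by such a $g$. Hence it contains all compact operators. By density, it suffices to consider $T=f\,m(D_2/D_1)$ with $\widehat f\in C_c^\infty(\R^2)$ and $m\in C_c^\infty(\R)$.

Let $\kappa$ be large. Constants below may depend on $f$ and $m$, but not on $\kappa$ or $w$. The operator $T\one_{\{|\xi_1|\leq\kappa\}}(D)$ is Hilbert-Schmidt, so we may replace $T_w$ by $f_wm_w(D)$, where
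$$
f_w(x):=f(A_{s_0}x),\qquad m_w(\xi):=m(s_0^{1/2}\xi_2/\xi_1)\one_{\{|\xi_1|>\kappa s_0\}}.
$$
Let $f_w$ act on $L^2(\nu)$ as multiplication by $f_w(b)$, and write
\begin{align}\label{twoterms}
Wf_wm_w(D)-\sigma_wW=(Wf_w-f_wW)m_w(D)+\big(f_wWm_w(D)-\sigma_wW\big).
\end{align}
It is enough to show that each term, restricted to $\NN(w,L)^c$, has norm $\lesssim\kappa^{-1/2}$ once $L$ is large in terms of $\kappa$.

For the first term, let $\chi_\zeta(x):=e^{2\pi i\zeta\cdot x}$. Then
\begin{align}\label{commutator}
\|(W\chi_\zeta-\chi_\zeta W)h\|^2=\int|\widehat h(\xi)|^2\sum_ss^{1/2}\int|\varphi_{s,\theta}(\xi+\zeta)-\varphi_{s,\theta}(\xi)|^2\,d\theta\,d\xi.
\end{align}
Take $\zeta\in A_{s_0}(\supp\widehat f)$ and $\xi\in\supp m_w$. We have
$$|\zeta|\lesssim s_0\leq|\xi|/\kappa\qquad\text{and}\qquad|\xi_1\zeta_2-\xi_2\zeta_1|\lesssim s_0^{1/2}|\xi|.$$
The angle between $\xi$ and $\xi+\zeta$ is thus $\lesssim s_0^{1/2}/|\xi|\leq(\kappa|\xi|)^{-1/2}$. Only scales $s\approx|\xi|$, and a set of $\theta$ of measure $\lesssim s^{-1/2}$, contribute to \eqref{commutator}. For these, $|\varphi_{s,\theta}(\xi+\zeta)-\varphi_{s,\theta}(\xi)|\lesssim\kappa^{-1/2}$. Since $f_w=\int\widehat f(\eta)\chi_{A_{s_0}\eta}\,d\eta$, the first term in \eqref{twoterms} has norm $\lesssim\kappa^{-1/2}$.

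The second term sends $h$ to $f_w(b)s^{-3/4}\big((\varphi_{s,\theta}r_{s,\theta})(D)h\big)(b)$, where
$$
r_{s,\theta}(\xi):=m_w(\xi)-m(s_0^{1/2}\tan\theta)\one_{\{s\geq s_0\}}.
$$
Let $\varepsilon_{s,\theta}$ be the supremum of $|r_{s,\theta}|$ on $\supp\varphi_{s,\theta}$. By \eqref{partition}, the norm we need is at most the supremum of $|f_w(b)|\varepsilon_{s,\theta}$ over $z=(s,\theta,b)\notin\NN(w,L)$. There are three ranges of $s$.

If $s<s_0$, then $\varepsilon_{s,\theta}=0$, because $|\xi|\leq2s$ on $\supp\varphi_{s,\theta}$.

If $s\geq\kappa^2s_0$, then $m_w(\xi)=m(s_0^{1/2}\xi_2/\xi_1)$ on $\supp\varphi_{s,\theta}$, since $|\xi_1|\approx|\xi|$ wherever the right side is nonzero. The function $\theta\mapsto m(s_0^{1/2}\tan\theta)$ has Lipschitz constant $\lesssim s_0^{1/2}$. So $\varepsilon_{s,\theta}\lesssim(s_0/s)^{1/2}\leq\kappa^{-1}$.

If $s_0\leq s<\kappa^2s_0$, then $\varepsilon_{s,\theta}\lesssim1$, and $\varepsilon_{s,\theta}=0$ unless $|\theta|\lesssim s_0^{-1/2}$. For such $\theta$,
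$$L<\omega(z,w)\lesssim\kappa^2(1+|A_{s_0}b|^2).$$
Hence $|f_w(b)|\leq\kappa^{-1}$ if $L$ is large in terms of $\kappa$.
\end{proof}

We pass to general molecules by the argument of \cite{MS2023}.

\begin{prop}\label{uniform}
Let $\{\psi_\lambda\}$ be a system of parabolic molecules of order $24$ with relatively separated parameters. Let $T\in\cA$ have a symbol $\sigma$ that is smooth on $\R^3$ and constant outside the unit ball. Put $\Delta_w:=\operatorname{diag}(\sigma_w(z_\lambda))$ and $K_w:=T_wS-S\Delta_w$. Then
$$
\lim_{L\to\infty}\sup_{w\in\PP}\big\|K_wP\{z_\lambda\notin\NN(w,L)\}\big\|=0.
$$
In particular, each $K_w$ is compact.
\end{prop}

\begin{proof}
The operator $G:=WS$ has kernel $G(z,\lambda)=\langle\psi_\lambda,\phi_z\rangle$. Let $G_R$ be its part where $\omega(z,z_\lambda)\leq R$. By Lemma \ref{orthogonality} and \eqref{tails}, $|G(z,\lambda)|$ satisfies the Schur test, and $\|G-G_R\|\lesssim1/R$. Since $S=W^*G$,
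\begin{align}\label{splitting}
K_w=(T_wW^*-W^*\sigma_w)G_R+W^*(\sigma_wG_R-G_R\Delta_w)+O(1/R)
\end{align}
in norm, uniformly in $w$.

Fix $R\geq1$. If $z_\lambda\notin\NN(w,L)$ and $G_R(z,\lambda)\neq0$, then by \eqref{submult} both $z$ and $z_\lambda$ lie outside $\NN(w,L')$, where $L':=cL/R$ for a small absolute constant $c$. Apply Lemma \ref{reference} to $T^*$ and take adjoints. It follows that the first term in \eqref{splitting}, restricted to these indices, tends to zero uniformly in $w$.

The operator $\sigma_wG_R-G_R\Delta_w$ has kernel $G_R(z,\lambda)(\sigma_w(z)-\sigma_w(z_\lambda))$. By the Schur test, the second term also tends to zero uniformly if, for large $L'$,
\begin{align}\label{oscillation}
|\sigma_w(z)-\sigma_w(z')|\lesssim(R/L')^{1/2}\quad\text{whenever }z,z'\notin\NN(w,L')\text{ and }\omega(z,z')\leq R.
\end{align}
To prove this, we may assume by symmetry that $\sigma_w(z)\neq\sigma(\infty)$. Then $s\geq s_0$, $|A_{s_0}b|\leq1$, and $|\tan\theta|\leq s_0^{-1/2}$. Thus $d(z,w)\lesssim1/s_0$ and $L'<\omega(z,w)\lesssim s/s_0$. For large $L'$, this gives $s'\geq s/R\geq s_0$ and
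$$\varepsilon:=s_0d(z,z')\leq Rs_0/s\lesssim R/L'.$$
From the definition of $d$ and \eqref{tilt},
$$
s_0|b_1-b_1'|\leq\varepsilon+\varepsilon^{1/2},\qquad s_0^{1/2}|b_2-b_2'|\leq\varepsilon^{1/2},\qquad s_0^{1/2}|\tan\theta-\tan\theta'|\lesssim\varepsilon^{1/2}.
$$
Since $\sigma$ is Lipschitz, \eqref{oscillation} follows.

Letting $L\to\infty$ and then $R\to\infty$ proves the limit. By \eqref{counting}, $K_w$ is then a norm limit of finite-rank operators.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
For (1), we apply Theorem \ref{Moments} with $x_\lambda=b_\lambda$, $\ell_\lambda=\R e_{\theta_\lambda}$, $p=6$, and $q=3$. Its first hypothesis follows from \eqref{molecule} and $|\xi|\leq s_\lambda|\eta|$. By Plancherel's theorem,
$$
\int|x-b_\lambda|^6|\psi_\lambda|^2\,dx\leq s_\lambda^{-3}\int|y|^6|g_\lambda|^2\,dy\lesssim s_\lambda^{-3}.
$$
By \eqref{molecule} and \eqref{angle},
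$$
\int\angle(\xi,\ell_\lambda)^6|\widehat\psi_\lambda|^2\,d\xi\lesssim s_\lambda^{-3}\int(1+|\eta|)^{-6}\,d\eta\lesssim s_\lambda^{-3}.
$$
This proves (1).

For (2), let $S^\dagger:=S^*(SS^*)^{-1}$ and $c_0:=\|S^\dagger\|^{-1}$. Then $Q:=I-S^\dagger S$ is the orthogonal projection onto $\ker S$. Let $\{\delta_\lambda\}$ be the standard basis of $\ell^2(\Lambda)$. We first show that, for some $\gamma>0$, the set
$$
\Lambda_0:=\{\lambda:\|Q\delta_\lambda\|\geq\gamma\}
$$
has relatively dense parameters.

Let $T$ be a $2\times2$ matrix over $\cA$ with symbol $\sigma^0$. Then $\ind T_w=\ind T\neq0$ by Lemma \ref{parity}, and $\Delta_w$ is unitary. The operators
$$K_w=T_wS-S\Delta_w\qquad\text{and}\qquad K_w':=T_w^*S-S\Delta_w^*$$
have norms bounded by some $C_1$ independent of $w$. By Proposition \ref{uniform}, applied to each entry, they are compact. It also gives an $L$, independent of $w$, such that both have norm at most $c_0/2$ on the range of $P\{z_\lambda\notin\NN(w,L)\}$.

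Since $SQ=0$, we have
\begin{align}\label{blocks}
(I-Q)\Delta_wQ=-S^\dagger K_wQ,\qquad(I-Q)\Delta_w^*Q=-S^\dagger K_w'Q.
\end{align}
So $\Delta_w$ is block diagonal with respect to $Q$, up to a compact operator. Its block on $(\ker S)^\perp$ is a compact perturbation of $S^\dagger T_wS$, and so has index $\ind T$. As $\Delta_w$ is unitary, the block $Q\Delta_wQ$ on $\ker S$ has index $-\ind T\neq0$. Hence there is a unit vector $c=Qc\in\ell^2(\Lambda;\mathbb C^2)$ with $Q\Delta_wc=0$ or $Q\Delta_w^*c=0$.

In the first case, \eqref{blocks} gives $1=\|(I-Q)\Delta_wc\|\leq c_0^{-1}\|K_wc\|$. In the second, the same holds with $K_w'$. In both cases, the choice of $L$ yields
$$
\Big(\frac{c_0}{2C_1}\Big)^2\leq\sum_{z_\lambda\in\NN(w,L)}|c_\lambda|^2\leq\sum_{z_\lambda\in\NN(w,L)}\|Q\delta_\lambda\|^2,
$$
where the last step uses $c=Qc$ and the Cauchy-Schwarz inequality. By \eqref{counting}, the last sum has $\lesssim L^3$ terms. One of them is therefore at least $\gamma^2$, with $\gamma>0$ independent of $w$. This proves the claim about $\Lambda_0$.

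We now select $\Lambda'$. Call a bounded matrix on $\ell^2(\Lambda)$ banded if, for some $R\geq1$, its entries vanish whenever $\omega(z_\lambda,z_{\lambda'})>R$. By \eqref{submult}, these matrices form a unital algebra. Its closure contains $S^*S$, by Lemma \ref{orthogonality} and \eqref{tails}. The spectrum of $S^*S$ lies in $\{0\}\cup[c_0^2,\|S\|^2]$, so $Q$ is a norm limit of polynomials in $S^*S$. Thus there is a banded $Q'$, with some bandwidth $R$, such that $\|Q-Q'\|\leq\gamma^2/4$.

Let $\Lambda'$ be a maximal subset of $\Lambda_0$ with $\omega(z_\lambda,z_{\lambda'})>R$ for distinct $\lambda,\lambda'\in\Lambda'$. Its parameters are relatively dense, by maximality and \eqref{submult}. The compression of $Q'$ to $\ell^2(\Lambda')$ is diagonal, and its entries have real part at least $3\gamma^2/4$. Therefore
$$
\|Qc\|^2=\langle Qc,c\rangle\geq\tfrac12\gamma^2\|c\|^2\qquad\text{for all }c\in\ell^2(\Lambda').
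$$
The adjoint of $Q:\ell^2(\Lambda')\to\ker S$ is the restriction map $\ker S\to\ell^2(\Lambda')$, which is consequently onto. Given $h=Sc\in L^2(\R^2)$, choose $c'\in\ker S$ that agrees with $c$ on $\Lambda'$. Then $h=S(c-c')$, and $c-c'$ vanishes on $\Lambda'$. So the synthesis operator of $\{\psi_\lambda\}_{\lambda\in\Lambda\setminus\Lambda'}$ is onto, and this family is a frame.
\end{proof}

\end{document}
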